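# The generalized degrees of freedom of arbitrary interference and broadcast networks under finite precision CSIT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the generalized degrees of freedom (GDoF) region of the $K$-user interference channel under finite precision transmitter channel knowledge (CSIT), for every $K$ and all channel strengths. The same single-letter formula covers X and broadcast channels with any numbers of antennas, and gives the capacity region to within $O(\log\log P)$ bits. For interference channels with at most four users, and for all networks with at most three receivers, the formula reduces to a linear program and Han–Kobayashi rate splitting is optimal. In general it involves the almost entropic cone, and we show that this is unavoidable. There is a 52-user interference channel whose region is not a polytope and on which linear schemes are strictly suboptimal. For unrestricted $K$, membership in the region is undecidable.

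## 1. Introduction

Davoodi and Jafar [1] found the GDoF of the symmetric $K$-user interference channel under finite precision CSIT and left the asymmetric problem open. The main previous results concern special cases:

- **Two users:** the interference channel [8], and the X and MISO broadcast channels [3].
- **Symmetric networks:** the result of [1] and its MIMO extension [4].
- **Weak interference:** regimes in which treating interference as noise is optimal [9, 10].
- **The three-user MISO broadcast channel:** a regime of strengths in which layered superposition is optimal [5].
- **Strengths in $\{0,1\}$**, which is topological interference management [11] with unit coherence time: classes of topologies [12, 13], including a characterization of those with $1/2$ DoF per user [6].

The main converse tools have been aligned image sets [2] and the sum-set inequalities derived from them [7]. To our knowledge, the regions for arbitrary strengths were unknown even for the three-user interference channel and the three-user MISO broadcast channel.

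Theorem 1 below solves the general problem. Theorem 2 makes the solution explicit for small networks. Theorem 3 shows that no comparably explicit solution exists for large ones.

The key step is to associate with every code a time-varying *floor* at each receiver. Up to a negligible rate, the receiver learns every transmitted binary digit that arrives above its floor, and everything below the floor is useless to it. Sorting the digits by the set of receivers that learn them turns any code into a superposition code whose layers may be dependent.

The collision estimate in Lemma 1 follows [2] and the potential-theoretic proofs of projection theorems [15]. Its analogue for linear schemes is the matroid union formula used in [13]. Our power rule extends that of [8]. Section 6 is in the spirit of Chan and Grant's construction for wired networks [16].

## 2. Model and results

### 2.1 The network

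Each transmitter $i$ has finitely many antennas. Let $\mathcal A$ be the set of all transmit antennas, and let $i(a)$ be the owner of antenna $a$. Receiver $k\in[K]$ has $N_k$ antennas and observes
$$
Y_k(t)=\sum_{a\in\mathcal A}P^{\alpha_{ka}/2}\,G_{ka}(t)X_a(t)+Z_k(t)\in\mathbb R^{N_k}.
$$
Here $\alpha_{ka}\in[0,L]$, the noise is i.i.d. standard Gaussian, and each $X_a$ has average power at most 1.

The coefficients $G$ are independent of the messages and the noise. The receivers know them, while the transmitters know only their law. For a constant $\Delta\ge1$ we assume:

- **(G1)** The entries of each matrix $(G_{ka}(t))_{a\in\mathcal A}$ have modulus at most $\Delta$, and its square minors have modulus at least $1/\Delta$.
- **(G2)** Any $r$ scalar coefficients have joint density at most $\Delta^r$, conditionally on any finite set of other coefficients.

With single antennas this is the real model of [1]. No independence or stationarity of the fading is assumed.

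Transmitter $i$ has an independent uniform message $W_{ki}$ for each receiver $k$. The interference channel is the case in which only the $W_{kk}$ have positive rate; there we write $d_k$ for $d_{kk}$. The broadcast channel is the case of one transmitter.

Logarithms are binary, and $m=\frac12\log P$. Let $\mathcal C(P)$ be the capacity region. The GDoF region $\mathcal D$ is the set of limits of $R(P)/m$ as $P\to\infty$, with $R(P)\in\mathcal C(P)$. Constants $c,c_0,c_1$ depend only on $L$, $\Delta$ and the numbers of antennas, and $c$ may change from line to line.

### 2.2 The region

A *polymatroid* is a monotone submodular set function $h$ with $h(\emptyset)=0$. We write $h(A\mid B)=h(A\cup B)-h(B)$, and $x(S)=\sum_{e\in S}x_e$ for a vector $x$.

A set function is *almost entropic* if it is a limit of functions $S\mapsto H(A_S)$ of finitely valued random variables $(A_e)$. These functions form a closed convex cone of polymatroids [17]. In particular, $S\mapsto H(A_S\mid U)$ is almost entropic.

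A *layer* is a pair $(i,J)$ with $\emptyset\ne J\subseteq[K]$. It is sent by transmitter $i$ and decoded by the receivers in $J$. Let $\Lambda^k$ be the set of layers with $k\in J$.

Given *floors* $\tau\in[0,L]^K$, define
$$
p_{a,J}(\tau)=\max_{j\notin J}(\alpha_{ja}-\tau_j)^+ ,
$$
where empty maxima are 0. This is the least power back-off on antenna $a$ that puts a layer below the floor of every receiver outside $J$. For $\mathcal S\subseteq\Lambda^k$, put
$$
e_a=\max_{J:\,(i(a),J)\in\mathcal S}\big(\alpha_{ka}-p_{a,J}(\tau)-\tau_k\big)^+,
\qquad
F_k(\mathcal S,\tau)=\max_{B\subseteq\mathcal A,\ |B|\le N_k}\ \sum_{a\in B}e_a. \tag{1}
$$
When $N_k=1$, this is simply the height above the floor of the strongest layer in $\mathcal S$. For a random floor vector $\tau$, let $f_k(\mathcal S)=\mathbb E F_k(\mathcal S,\tau)$.

Let $E_i$ consist of the layers of transmitter $i$ and one symbol $w_{ki}$ for each of its messages. Write $w_k=\{w_{ki}\}_i$. Given set functions $h_i$ on $E_i$, put $h(S)=\sum_i h_i(S\cap E_i)$.

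**Definition.** $\mathcal R$ is the set of $d=(d_{ki})\ge0$ for which there are a random floor vector and almost entropic functions $h_i$ satisfying
$$
d(\mathcal M)\le h(\mathcal M)\quad\text{for every set $\mathcal M$ of message symbols,} \tag{2}
$$
$$
h(w_k\cup\mathcal S\mid\Lambda^k\setminus\mathcal S)\le f_k(\mathcal S)\quad\text{for all $k$ and all $\mathcal S\subseteq\Lambda^k$.} \tag{3}
$$

The vector $(F_k(\mathcal S,\tau))_{k,\mathcal S}$ is continuous in $\tau$, and affine on each cell of an explicit finite polyhedral subdivision of $[0,L]^K$. So $\tau$ may be restricted to the vertices of that subdivision, and the possible vectors $f$ form a polytope.

**Theorem 1.** *For every network, $\mathcal D=\mathcal R$. More precisely, for $P\ge16$ the following hold coordinatewise.*

1. *If $d\in\mathcal R$, then $(md-c)^+\in\mathcal C(P)$.*
2. *If $R\in\mathcal C(P)$, then $R\le md+c\log m$ for some $d\in\mathcal R$.*

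In particular, the GDoF region does not depend on the fading law.

Independent layers give Han–Kobayashi rate splitting [14] with coded time sharing. Let $\mathcal R_{\rm split}$ be the set of $d\ge0$ for which there are a random floor vector and rates $r_{kiJ}\ge0$, for $k\in J$, such that
$$
d_{ki}\le\sum_{J\ni k}r_{kiJ},\qquad
\sum_{(i,J)\in\mathcal S}\ \sum_{j\in J}r_{jiJ}\le f_k(\mathcal S)\quad(\mathcal S\subseteq\Lambda^k). \tag{4}
$$
This is a polytope given by a finite linear program. Taking independent sub-messages of entropies $r_{kiJ}$ shows that $\mathcal R_{\rm split}\subseteq\mathcal R$.

**Theorem 2.** *For all strengths and all numbers of antennas, $\mathcal D=\mathcal R_{\rm split}$ in each of these cases:*

- *(a) any network with at most three receivers;*
- *(b) any interference channel in which each transmitter has positive strength to at most three unintended receivers, and in particular every interference channel with $K\le4$.*

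Call a single-antenna interference channel *topological* if $\alpha_{ki}\in\{0,1\}$ and $\alpha_{kk}=1$.

**Theorem 3.** *For each $N\ge2$ there are an explicit topological channel with $3\cdot2^N+2N-4$ users and an explicit rational affine map $v\mapsto d(v)$ with the following property. For every set function $v$ on $[N]$ with $v(\emptyset)=0$ and $0\le v(J)\le v([N])\le1/N$,*
$$
d(v)\in\mathcal D\iff v\text{ is almost entropic}.
$$
*Consequently:*

- *(a) For the 52-user channel obtained with $N=4$, the region $\mathcal D$ is not a polytope.*
- *(b) For that channel, $\mathcal D$ is strictly larger than both $\mathcal R_{\rm split}$ and the closure of the region of linear precoding schemes.*
- *(c) No algorithm decides, given a topological channel and a rational vector $d$, whether $d\in\mathcal D$.*

## 3. The converse

Define $\mathcal R_\varepsilon$ like $\mathcal R$, with $\varepsilon$ added to the right sides of (2) and (3). Taking $\mathcal S=\Lambda^k$ shows that all values of $h$ are at most $\sum_k(N_kL+\varepsilon)$. By compactness, each $\mathcal R_\varepsilon$ is closed and $\bigcap_{\varepsilon>0}\mathcal R_\varepsilon=\mathcal R$.

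### 3.1 Every input has a floor

Fix $m\ge2$, a receiver $k$ and a blocklength $n$. Put $N=N_k$ and $M=\lfloor mL\rfloor$. Let $x\in[0,1)^{\mathcal A\times[n]}$ and $s\in\{0,\dots,M\}^n$, and write $|s|=\sum_ts_t$.

For $r\ge1$, call the $r$-th binary digit of $x_a(t)$ *visible above $s$* if $r\le m\alpha_{ka}-s_t$. The visible digits are recorded by the integer array
$$
x[s]=\big(\lfloor2^{\rho_a(t)}x_a(t)\rfloor\big)_{a,t},\qquad\rho_a(t)=\lfloor m\alpha_{ka}-s_t\rfloor^+ .
$$

**Lemma 1.** *Let the input $X\in[0,1)^{\mathcal A\times[n]}$ be finitely valued and independent of $(G,Z)$. Put $\pi_s(x)=\Pr(X[s]=x[s])$, and let $S(x)$ maximize $2^{-N|s|}\pi_s(x)$ over $s$. Then*
$$
I(X;Y_k\mid G)\ge\mathbb E\big[-\log\pi_{S(X)}(X)+N|S(X)|\big]-cn\log m .
$$

*Proof.* Let $\varphi$ be the standard Gaussian density on $\mathbb R^{Nn}$, and let $y_G(x)$ be the noiseless output. Put
$$
\kappa(x,x')=\mathbb E_{G,Z}\,\varphi\big(Z_k+y_G(x)-y_G(x')\big).
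$$
Given $G$, the output has density $\sum_{x'}\Pr(X=x')\varphi(y-y_G(x'))$. Apply Jensen's inequality in $(G,Z)$ to its differential entropy, and subtract the entropy of the noise. This gives
$$
I(X;Y_k\mid G)\ge-\mathbb E\log\sum_{x'}\Pr(X=x')\,\kappa(X,x')-cn. \tag{5}
$$

Fix $x,x'$ and let $\delta_t=\max_a2^{m\alpha_{ka}}|x_a(t)-x'_a(t)|$. For each $t$ with $\delta_t\ge1$, select an antenna $a$ attaining this maximum. Integrate over the $N$ entries of each selected $G_{ka}(t)$, conditionally on the noise and the remaining coefficients. Each scalar Gaussian factor integrates to $1/\delta_t$, and the factors at the other times are at most 1. By (G2),
$$
\kappa(x,x')\le\Delta^{Nn}\prod_t\max(1,\delta_t)^{-N}\le\Delta^{Nn}2^{-N|s|},
$$
where $s_t=\min\{M,\lfloor\log\max(1,\delta_t)\rfloor\}$.

For this $s$ we have $\|x[s]-x'[s]\|_\infty\le2$. Indeed, entries with $\rho_a(t)=0$ vanish. If $\rho_a(t)\ge1$, then $s_t<M$, so $\delta_t<2^{s_t+1}$ and $2^{\rho_a(t)}|x_a(t)-x'_a(t)|<2$.

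Let $q_s(x)=\Pr(\|X[s]-x[s]\|_\infty\le2)$. We obtain
$$
\sum_{x'}\Pr(X=x')\kappa(x,x')
\le\Delta^{Nn}\sum_s2^{-N|s|}q_s(x)
\le\Delta^{Nn}\,2^{-N|S(x)|}\pi_{S(x)}(x)\sum_s\frac{q_s(x)}{\pi_s(x)}.
$$
Each integer array is within distance 2 of $5^{|\mathcal A|n}$ arrays, so $\mathbb E[q_s(X)/\pi_s(X)]\le5^{|\mathcal A|n}$. By Jensen's inequality,
$$
\mathbb E\log\sum_s\frac{q_s(X)}{\pi_s(X)}\le n\log(M+1)+n|\mathcal A|\log5\le cn\log m .
$$
Substituting in (5) proves the lemma. ∎

### 3.2 Every code is layered

**Proposition 1.** *If $m\ge2$ and $R\in\mathcal C(P)$, then $R/m\in\mathcal R_\varepsilon$ with $\varepsilon=c(\log m)/m$.*

*Proof.* Since $\mathcal R_\varepsilon$ is closed, we may assume that $R$ is achieved by deterministic codes with vanishing error probability. Put $W_k=(W_{ki})_i$. By Fano's inequality, $H(W_k\mid Y_k,G)\le n$ for large $n$. Below, $\eta$ denotes any quantity of the form $cn\log m$.

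**Step 1: the floors.** Let $O=(\lfloor X_a(t)\rfloor)_{a,t}$, and let $O_i$ be the part belonging to transmitter $i$. Comparing with the law $2^{-|z|}/3$ on $\mathbb Z$ and using the power constraint gives $H(O)\le cn$.

For each $k$, apply Lemma 1 to $X-O$, conditionally on $(O,W_k)$. This yields a floor sequence $S_k$ that is a function of the messages. Set
$$
U=(O,S_1,\dots,S_K),\qquad\text{so that }H(U)\le\eta .
$$
Let $V_{ki}$ be the list of digits of transmitter $i$ that are visible at receiver $k$ above $S_k$.

Given $(O,W_k)$, the inputs of different transmitters are independent. So the probability $\pi_{S_k}$ in Lemma 1 is a product over $i$. Its $i$-th factor is the value at $V_{ki}$ of a probability mass function determined by $(O_i,W_{ki},S_k)$. By Gibbs' inequality, the expected negative logarithm of that factor is at least $H(V_{ki}\mid U,W_{ki})$. Hence
$$
I(X;Y_k\mid G,O,W_k)\ge\sum_iH(V_{ki}\mid U,W_{ki})+N_k\mathbb E|S_k|-\eta .
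$$
The Fano bound and $H(O)\le cn$ give
$$
I(W_k;Y_k\mid G,O)\ge H(W_k)-\eta\ge\sum_iH(W_{ki}\mid U)-\eta .
$$
The two left sides add up to $I(X;Y_k\mid G,O)$, which is at most $I(X;Y_k\mid G,U)+H(U)$. Therefore
$$
\sum_iH(W_{ki},V_{ki}\mid U)+N_k\mathbb E|S_k|\le I(X;Y_k\mid G,U)+\eta. \tag{6}
$$

**Step 2: the layers.** Let $A_{(i,J)}$ list those digits of transmitter $i$ that are visible at exactly the receivers in $J$. Their positions are determined by $U$. Let $A_{w_{ki}}=W_{ki}$, and define the almost entropic functions
$$
h_i(B)=\frac{H(A_B\mid U)}{nm},\qquad B\subseteq E_i .
$$
Put $\tau(t)=(S_k(t)/m)_k$, and let $\tau$ be its value at a uniformly random time.

The sum in (6) equals $nm\,h(w_k\cup\Lambda^k)$. Also,
$$
nm\,h(\mathcal M)\ge H(A_{\mathcal M}\mid U)\ge nR(\mathcal M)-\eta,
$$
which is (2) for $R/m$, up to $\varepsilon$.

**Step 3: an upper bound.** Fix $\mathcal S\subseteq\Lambda^k$ and reveal $\Theta=(U,A_{\Lambda^k\setminus\mathcal S})$. Suppose the $r$-th digit of $X_a(t)$ is not revealed. There are two possibilities.

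- It is invisible at $k$. Then $r>m\alpha_{ka}-S_k(t)$.
- It belongs to a layer $(i(a),J)\in\mathcal S$. Then it is invisible outside $J$, so $r>m\,p_{a,J}(\tau(t))$.

In both cases $m\alpha_{ka}-r<S_k(t)+me_a$, where $e_a$ is given by (1) at $\tau(t)$. So the unrevealed part of $2^{m\alpha_{ka}}X_a(t)$ has modulus at most $2\cdot2^{S_k(t)+me_a}$.

Given $(G,\Theta)$, subtract the revealed part from $Y_k(t)$. The remainder has second-moment matrix at most
$$
I+c\sum_a4^{S_k(t)+me_a}\,G_{ka}(t)G_{ka}(t)^{\mathsf T}.
$$
By the Cauchy–Binet formula, the determinant of this matrix is at most $c\,4^{N_kS_k(t)+mF_k(\mathcal S,\tau(t))}$. The Gaussian maximum-entropy bound now gives
$$
\begin{aligned}
I(X;Y_k\mid G,U)&\le H(A_{\Lambda^k\setminus\mathcal S}\mid U)+I(X;Y_k\mid G,\Theta)\\
&\le nm\,h(\Lambda^k\setminus\mathcal S)+N_k\mathbb E|S_k|+nm\,f_k(\mathcal S)+cn .
\end{aligned}
$$
Combine this with (6). The terms $N_k\mathbb E|S_k|$ cancel, leaving (3) up to $\varepsilon$. ∎

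## 4. Achievability

We use the random binning lemma of Yassaee, Aref and Gohari [18, Theorem 1]. Let $(A_w^n)_w$ be $n$ i.i.d. copies of a finitely valued random vector. Bin each $A_w^n$ independently and uniformly at rate $b_w$. If $b(\mathcal M)<H(A_{\mathcal M})$ for all nonempty $\mathcal M$, then the joint law of the bin indices tends to the uniform law in total variation, in expectation over the binning.

**Proposition 2.** *If $d\in\mathcal R_\varepsilon$, then $(m(d-2\varepsilon)-c)^+\in\mathcal C(P)$ for every $m\ge2$.*

*Proof.* **Sources and signals.** Choose finitely valued variables $(A_e)$, independent across transmitters, with $|H(A_B)-mh(B)|\le1/4$ for all $B$. Take $n$ i.i.d. copies. We may assume that $\tau$ has finite support. Fix schedules $\tau(1),\dots,\tau(n)$ whose empirical laws converge to its law.

For each layer $(i,J)$ and each possible value of $A^n_{(i,J)}$, draw an independent codeword. Its entries are independent over times $t$ and antennas $a$ of transmitter $i$, and are uniform on
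$$
2^{-K-mp_{a,J}(\tau(t))}\,[-1,1].
$$
Each transmitter sends the sum of the codewords selected by its layer sequences. Then $|X_a(t)|\le1$.

**List decoding.** Call a tuple of sequences *typical* if every sub-tuple, with index set $B$, has probability within a factor $2^{n/4}$ of $2^{-nH(A_B)}$.

For a candidate tuple indexed by $w_k\cup\Lambda^k$, let $D(t)$ be $Y_k(t)$ minus the received contribution of the candidate's codewords. Receiver $k$ lists all typical candidates that satisfy
$$
\sum_t\|2^{-m\tau_k(t)}D(t)\|^2\le c_0n. \tag{7}
$$
Layers outside $\Lambda^k$ arrive with amplitude at most $c\,2^{m\tau_k(t)}$. So, for a suitable $c_0$, the true tuple is listed with probability tending to 1.

Suppose the true tuple is typical. Consider the typical candidates whose layer sequences differ from the true ones exactly on $\mathcal S\subseteq\Lambda^k$. By typicality and the relaxed form of (3), their number is at most $2^{n(mf_k(\mathcal S)+m\varepsilon+1)}$.

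The codewords that such a candidate selects on $\mathcal S$ are independent of $G$, $Y_k$ and the true codewords. At each time $t$, take a maximizing set $B$ in (1) with all $e_a>0$. For each $a\in B$, select the candidate's codeword entry at $(a,t)$ in a layer attaining $e_a$. Condition on everything except the selected entries.

By (G1), the first $|B|$ coordinates of $2^{-m\tau_k(t)}D(t)$ then have density at most $c\,2^{-mF_k(\mathcal S,\tau(t))}$, independently over $t$. In any dimension, a ball of squared radius $c_0n$ has volume at most $e^{\pi c_0n}$, because $\int e^{-\pi\|u\|^2}du=1$. So for large $n$ the candidate passes (7) with probability at most $2^{-n(mf_k(\mathcal S)-c)}$.

Summing over $\mathcal S$, the expected list size is at most $2^{n(m\varepsilon+c_1)}$.

**From lists to messages.** Put
$$
\gamma=m\varepsilon+c_1+1,\qquad R_w=m(d_w-\varepsilon)-\gamma-1,
$$
and discard the message symbols with $R_w\le0$. For each remaining $w$, bin $A_w^n$ randomly into a pair $(M_w,C_w)$ of rates $(R_w,\gamma)$.

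A receiver that is told $C_w$ can identify $A_w^n$ in its list, and hence find $M_w$. Indeed, a wrong listed sequence has the same check $C_w$ with total probability $O(2^{-n})$.

For every nonempty set $\mathcal M$ of remaining symbols, the relaxed form of (2) gives
$$
\sum_{w\in\mathcal M}(R_w+\gamma)\le mh(\mathcal M)-1<H(A_{\mathcal M}).
$$
By the binning lemma, $(M_w,C_w)_w$ is asymptotically uniform.

Now draw these indices exactly uniformly, and let each transmitter sample its source sequences conditionally on its own indices. The sources of different transmitters are independent, so this changes the joint law by $o(1)$ in total variation. The error probability therefore still tends to 0. Fixing good values of the codebooks, binnings, checks and sampling randomness gives deterministic codes for the messages $M_w$. ∎

**Proof of Theorem 1.** Proposition 2 with $\varepsilon=0$ gives part 1 and $\mathcal R\subseteq\mathcal D$. Proposition 1 gives $\mathcal D\subseteq\bigcap_{\varepsilon>0}\mathcal R_\varepsilon=\mathcal R$.

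For part 2, let $R\in\mathcal C(P)$, so that $R/m\in\mathcal R_\varepsilon$ with $\varepsilon=c(\log m)/m$. Apply Proposition 2 to this fixed vector and fixed $\varepsilon$, at powers tending to infinity. It shows that $(R/m-2\varepsilon)^+\in\mathcal D=\mathcal R$. ∎

## 5. When rate splitting is optimal

We use two properties of $f_k$.

First, $f_k$ is a polymatroid. Indeed,
$$
F_k(\mathcal S,\tau)=\int_0^\infty\min\big(N_k,\#\{a:e_a>\theta\}\big)\,d\theta,
$$
and each integrand is a truncated coverage function of $\mathcal S$.

Second, shrinking $J$ can only increase $p_{a,J}$. So $f_k(\mathcal S)$ is unchanged when $\mathcal S$ is *closed downward*, that is, when we add layers $(i,J')\in\Lambda^k$ with $J'\subseteq J$ for some $(i,J)\in\mathcal S$.

An *up-set* is a family of sets that is closed under taking supersets.

**Lemma 2.** *Let $|\Gamma|\le3$, and let $g$ be a polymatroid whose ground set is the power set of $\Gamma$. There are numbers $x_I\ge0$, for $I\subseteq\Gamma$, such that $x(\mathcal U)\ge g(\mathcal U)$ for every up-set $\mathcal U$, with equality for each $\mathcal B_k=\{I:k\in I\}$.*

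*Proof.* Suppose $|\Gamma|=3$, and let $\mathcal Q=\{I:|I|\ge2\}$. Define
$$
x_I=g(\{I\}\mid\mathcal Q\setminus\{I\})\ \text{ if }|I|=2,\qquad
x_\Gamma=g(\mathcal Q)-\sum_{|I|=2}x_I,
$$
$$
x_I=g(\{I\}\mid\{I':I'\supsetneq I\})\ \text{ if }|I|\le1 .
$$
For a nonempty up-set $\mathcal U\subseteq\mathcal Q$, the chain rule and submodularity give
$$
x(\mathcal U)=g(\mathcal Q)-\sum_{I\in\mathcal Q\setminus\mathcal U}g(\{I\}\mid\mathcal Q\setminus\{I\})\ge g(\mathcal U),
$$
with equality if $|\mathcal Q\setminus\mathcal U|\le1$. In particular, $x_\Gamma\ge0$.

Build a general up-set from its part in $\mathcal Q$ by adding the other members in order of decreasing size. Adding $I$ increases $g$ by at most $x_I$, which proves the inequality. For $\mathcal B_k$, the part in $\mathcal Q$ omits just one member, and adding $\{k\}$ increases $g$ by exactly $x_{\{k\}}$. So equality holds.

If $|\Gamma|<3$, add dummy indices and give rank zero to every $I$ containing one. Equality for the dummy indices forces $x_I=0$ for those $I$. ∎

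**Proof of Theorem 2(a).** Let $(d,h,\tau)$ satisfy (2) and (3). Apply Lemma 2 to the layers of each transmitter, with $\Gamma=[K]$ and with $J=\emptyset$ as an element of rank zero.

If $\mathcal S\subseteq\Lambda^k$ is downward closed, then $\Lambda^k\setminus\mathcal S$ is an up-set at each transmitter. Therefore
$$
x(\mathcal S)=x(\Lambda^k)-x(\Lambda^k\setminus\mathcal S)\le h(\Lambda^k)-h(\Lambda^k\setminus\mathcal S)\le f_k(\mathcal S).
$$
Closing downward extends this to all $\mathcal S\subseteq\Lambda^k$.

Fix a transmitter $i$. Condition (3) with $\mathcal S=\emptyset$ gives $h_i(w_{ki}\mid\mathcal B_k)=0$. Together with (2), this shows that for every $T\subseteq[K]$,
$$
\sum_{k\in T}d_{ki}\le h_i\Big(\bigcup_{k\in T}\mathcal B_k\Big)\le\sum_{J:\,J\cap T\ne\emptyset}x_{(i,J)} .
$$
By the max-flow min-cut theorem, each $x_{(i,J)}$ can be divided among the receivers in $J$ so that every receiver $k$ gets at least $d_{ki}$ in total. This is (4). ∎

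**Proof of Theorem 2(b).** Let $(d,h,\tau)$ satisfy (2) and (3). Let $\Gamma_i$ be the set of unintended receivers that hear transmitter $i$ with positive strength. Call the layers $(i,I\cup\{i\})$ with $I\subseteq\Gamma_i$ *reduced*.

Map each layer to a reduced one by $\sigma(i,J)=(i,(J\cap\Gamma_i)\cup\{i\})$. This never increases a back-off. Apply Lemma 2, with $\Gamma=\Gamma_i$, to $g_i(\mathcal U)=h_i(\sigma^{-1}\mathcal U)$. This gives weights $x$ on the reduced layers.

Fix $k$. Let $\mathcal O_k$ be the set of reduced layers of transmitter $k$, and let $\mathcal T_k$ be the set of all other reduced layers in $\Lambda^k$. We claim that for $\mathcal O\subseteq\mathcal O_k$ and $\mathcal T\subseteq\mathcal T_k$,
$$
\big(d_k-x(\mathcal O_k\setminus\mathcal O)\big)^++x(\mathcal T)\le f_k(\mathcal O\cup\mathcal T). \tag{8}
$$
It suffices to treat sets that are downward closed among the reduced layers. Apply (3) to $\mathcal S=\sigma^{-1}(\mathcal O\cup\mathcal T)\cap\Lambda^k$. The right side of (3) is at most $f_k(\mathcal O\cup\mathcal T)$. The left side is a sum of nonnegative terms, one for each transmitter.

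- The term of transmitter $k$ is at least $d_k-g_k(\mathcal O_k\setminus\mathcal O)\ge d_k-x(\mathcal O_k\setminus\mathcal O)$.
- The term of a transmitter $i$ with $k\in\Gamma_i$ is at least $g_i(\mathcal B_k)-g_i(\mathcal B_k\setminus\mathcal T)$. By Lemma 2, this is at least the $x$-weight of its layers in $\mathcal T$.

This proves (8). Now define
$$
\psi(\mathcal O)=\min_{\mathcal T\subseteq\mathcal T_k}\{f_k(\mathcal O\cup\mathcal T)-x(\mathcal T)\}.
$$
This function is monotone and submodular because $f_k$ is, and $\psi(\emptyset)=0$ by (8). Edmonds' formula for a polymatroid [19, Chapter 44] states that
$$
\max\{r(\mathcal O_k):0\le r\le x,\ r(\mathcal O)\le\psi(\mathcal O)\ \forall\mathcal O\}
=\min_{\mathcal O}\{\psi(\mathcal O)+x(\mathcal O_k\setminus\mathcal O)\}.
$$
By (8), the right side is at least $d_k$.

Choose a maximizer $r$ on $\mathcal O_k$ for every $k$, and give the non-reduced layers rate zero. Since $r\le x$ everywhere,
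$$
r(\mathcal O\cup\mathcal T)\le\psi(\mathcal O)+x(\mathcal T)\le f_k(\mathcal O\cup\mathcal T).
$$
This is (4). ∎

**Example.** Consider the three-antenna, three-user MISO broadcast channel with $\alpha_{kk}=1$ and $\alpha_{ka}=2$ for $a\ne k$. It is singled out in [5] as a challenging case, with an upper bound of $15/4$ on the sum GDoF. The exact value is $10/3$.

By symmetry and convexity, we may give the layers with $|J|=1,2,3$ rates $x,y,z$. Let $A$, $B$, $C$ be the sums over $k$ of $F_k$, evaluated on the layers of $\Lambda^k$ with $|J|\le1,2,3$ respectively. Then (4) gives
$$
3x\le\mathbb EA,\qquad3(x+2y)\le\mathbb EB,\qquad3(x+2y+z)\le\mathbb EC.
$$
So the sum GDoF $3x+3y+z$ is at most $\mathbb E[3A+B+2C]/6$.

Order the numbers $u_k=2-\tau_k$ so that $2\ge u_1\ge u_2\ge u_3\ge0$. Formula (1) gives
$$
\begin{aligned}
A&=u_1-\max(u_2-1,u_3)+\big(u_2-\max(u_1-1,u_3)\big)^+,\\
B&=u_1+u_2-2(u_3-1)^++\big(u_3-(u_2-1)^+\big)^+,\\
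C&=u_1+u_2+u_3 .
\end{aligned}
$$
If $u_3\le1$, then $(A,B,C)\le(2,4,5)$. If $u_3\ge1$, then $(A,B,C)\le(4-2u_3,\,5-u_3,\,4+u_3)$. In both cases $3A+B+2C\le20$.

For achievability, let $\tau$ be a uniformly random permutation of $(0,0,1)$. The downward closed sets with one, two, three and four layers have $f_k=\frac23,1,\frac43,\frac53$. So $(x,y,z)=(\frac23,\frac13,\frac13)$ is feasible and attains $10/3$.

## 6. Large networks

### 6.1 The region of a topological channel

Let $\mathcal N(k)=\{i:\alpha_{ki}=1\}$ be the set of transmitters that receiver $k$ hears. It includes $k$ itself.

A *slot system* for $d\ge0$ consists of a finite probability space $(\Omega,\mu)$ with positive atoms, subsets $\Omega_k\subseteq\Omega$, and polymatroids $g_i$ on $\Omega$ such that
$$
d_k\le g_k(\Omega_k),\qquad
\sum_{i\in\mathcal N(k)}g_i(\Omega_k\mid S)\le\mu(\Omega_k\setminus S)\quad\text{for all }S\subseteq\Omega. \tag{9}
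$$
By submodularity, it suffices to check $S\subseteq\Omega_k$. One can think of $\Omega_k$ as the times at which receiver $k$ listens.

**Proposition 3.** *For a topological channel, $d\in\mathcal D$ if and only if $d$ has a slot system in which every $g_i$ is almost entropic.*

*Proof.* Let $(d,h,\tau)$ satisfy (2) and (3), with $L=1$. Draw $\theta$ uniformly from $[0,1]$ and put $\omega_k=\mathbf 1[\theta<1-\tau_k]$. Let $\mu$ be the law of $\omega\in\{0,1\}^K$, let $\Omega$ be its support, and put $\Omega_k=\{\omega:\omega_k=1\}$.

Call a layer $(i,J)$ *active* at $\omega$ if $\omega_j=0$ for every $j\notin J$ that hears $i$. Let $g_i(S)$ be the value of $h_i$ on the layers that are active somewhere in $S$. Then $g_i$ is almost entropic.

A layer is active exactly when $\theta\ge p_{i,J}(\tau)$. So if $\mathcal S\subseteq\Lambda^k$ consists of layers of transmitters in $\mathcal N(k)$, then
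$$
f_k(\mathcal S)=\mu\{\omega\in\Omega_k:\text{some layer of $\mathcal S$ is active at }\omega\}.
$$
Given $S\subseteq\Omega_k$, let $\mathcal S$ consist of all such layers that are active nowhere in $S$. Every layer of a heard transmitter that is active somewhere in $S$ belongs to $\Lambda^k$. Hence (3) gives
$$
\sum_{i\in\mathcal N(k)}\big[h_i\big((w_k\cup\Lambda^k)\cap E_i\big)-g_i(S)\big]\le\mu(\Omega_k\setminus S),
$$
and every summand is nonnegative. Taking $S=\Omega_k$ shows that the first term in each bracket equals $g_i(\Omega_k)$. With (2), this yields (9).

Conversely, take a slot system with almost entropic $g_i$. Put $\tau_k(\omega)=0$ on $\Omega_k$ and $\tau_k(\omega)=1$ elsewhere. Define $h_i$ by grouping elements of $g_i$ as follows.

- The layer $(i,J)$ receives those $\omega$ for which $J=\{k:i\in\mathcal N(k),\ \omega\in\Omega_k\}$.
- The symbol $w_{ii}$ receives $\Omega_i$, and the other message symbols receive $\emptyset$.

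Then (2) holds. Given $\mathcal S\subseteq\Lambda^k$, let $S$ be the set of $\omega\in\Omega_k$ assigned to no layer in $\mathcal S$. A layer has back-off zero at each $\omega$ assigned to it, so $f_k(\mathcal S)\ge\mu(\Omega_k\setminus S)$. The left side of (3) is at most $\sum_{i\in\mathcal N(k)}g_i(\Omega_k\mid S)$. So (3) follows from (9). ∎

### 6.2 The construction

Put $p=1/N$. In the table, $j$ ranges over $[N]$ and $J$ over the nonempty subsets of $[N]$. The users $\ell_J$ and $z_J$ exist only for $J\ne[N]$.

| User | Interferers heard by its receiver | Coordinate of $d(v)$ |
|---|---|---|
| $0$ | none | $v([N])$ |
| $b_j$ | $b_l,b'_l$ for all $l\ne j$ | $p$ |
| $b'_j$ | none | $p$ |
| $u_J$ | $0$, and $b_l,b'_l$ for all $l\notin J$ | $p\lvert J\rvert-v(J)$ |
| $\ell_J$ | $0$ | $1-p\lvert J\rvert-v([N])+v(J)$ |
| $z_J$ | $\ell_J$, and $b_l,b'_l$ for all $l\notin J$ | $p\lvert J\rvert$ |

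There are $3\cdot2^N+2N-4$ users. The pairs $b_j,b'_j$ divide time into $N$ equal parts. The users $u_J$ and $\ell_J$ bound, from above and from below, the entropy that user 0 places in the parts indexed by $J$. The user $z_J$ keeps $\ell_J$ out of those parts.

**Lemma 3.** *If $v$ is almost entropic and $v([N])\le p$, then $d(v)\in\mathcal D$.*

*Proof.* Let $\Omega=[N]$ with the uniform law, and set
$$
\Omega_0=\Omega_{\ell_J}=[N],\qquad\Omega_{b_j}=\Omega_{b'_j}=\{j\},\qquad\Omega_{u_J}=\Omega_{z_J}=J .
$$
Put $g_0=v$. For $i\ne0$, put $g_i(S)=d_i\mathbf 1[S\cap Q_i\ne\emptyset]$. Here $Q_{\ell_J}=[N]\setminus J$, and $Q_i=\Omega_i$ for the other users. All these functions are almost entropic, and $g_k(\Omega_k)=d_k$.

It remains to check the second condition of (9) for $S\subsetneq\Omega_k$.

- At receivers $b_j$, $b'_j$ and $z_J$, every interferer has $g_i(\Omega_k)=0$, and $d_k=\mu(\Omega_k)$.
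- At receiver $0$, the left side is at most $v([N])\le p$.
- At receiver $u_J$, equality holds for $S=\emptyset$. Otherwise the left side is $v(J\mid S)\le p$.
- At receiver $\ell_J$, the left side is at most $p$ if $S\not\subseteq J$. If $S\subseteq J$, it equals $1-p|J|+v(J)-v(S)\le1-p|S|$.

Proposition 3 completes the proof. ∎

**Lemma 4.** *In any slot system for $d(v)$, there is a partition $T_1,\dots,T_N$ of $\Omega$ such that, with $T_J=\bigcup_{j\in J}T_j$,*
$$
v(J)=\hat g(T_J),\qquad\text{where }\ \hat g(T)=\min_{S\subseteq T}\{g_0(S)+\mu(T\setminus S)\}.
$$

*Proof.* Keeping only the term $i=k$ in (9) gives, for all $k$ and $S$,
$$
g_k(S)\ge d_k-\mu(\Omega_k\setminus S)\ge d_k-\mu(S^c). \tag{10}
$$

**The partition.** Fix $j$, let $k=z_{[N]\setminus\{j\}}$, and put $T_j=\Omega_k^c$ and $t=\mu(T_j)$. Condition (9) with $S=\emptyset$ gives
$$
g_{b_j}(T_j^c)+g_{b'_j}(T_j^c)\le p-t .
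$$
Each term on the left is nonnegative, and is at least $p-t$ by (10). Hence $t=p$ and both terms vanish.

Now let $k$ be any receiver that hears both $b_j$ and $b'_j$. For either of these transmitters, (10) gives
$$
g_i(\Omega_k\mid T_j^c)=g_i(\Omega_k\cup T_j^c)\ge\mu(\Omega_k\cap T_j).
$$
Condition (9) with $S=T_j^c$ then gives $2\mu(\Omega_k\cap T_j)\le\mu(\Omega_k\cap T_j)$. So $\Omega_k$ is disjoint from $T_j$.

The first inequality in (10), with $k=b_j$ and $S=T_j^c$, shows that $T_j\subseteq\Omega_{b_j}$. Receiver $b_j$ hears every other pair, so the sets $T_j$ are disjoint. Each has mass $1/N$, so they partition $\Omega$. It also follows that $\Omega_{u_J}$ and $\Omega_{z_J}$ lie in $T_J$.

**The upper bound.** Condition (9) at $u_J$ with $S=\emptyset$ gives
$$
p|J|-v(J)+g_0(\Omega_{u_J})\le\mu(\Omega_{u_J}).
$$
Hence $\hat g(T_J)\le v(J)$.

**The lower bound.** For $J=[N]$, the bound $\hat g(T_J)\ge v(J)$ is (10) with $k=0$.

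Let $J$ be a proper subset, and write $\ell=\ell_J$. Condition (9) at $z_J$ with $S=\emptyset$ forces $\Omega_{z_J}=T_J$ and $g_\ell(T_J)=0$. So for $S\subseteq T_J$ we have $g_\ell(\Omega_\ell\mid S)\ge d_\ell$. By (10),
$$
g_0(\Omega_\ell\mid S)\ge d_0-\mu\big((\Omega_\ell\cup S)^c\big)-g_0(S).
$$
Inserting both bounds in (9) at receiver $\ell$ gives $d_\ell+d_0\le g_0(S)+\mu(S^c)$. Since $d_\ell+d_0=\mu(T_J^c)+v(J)$, this says that $v(J)\le g_0(S)+\mu(T_J\setminus S)$. ∎

### 6.3 Proof of Theorem 3

The function $\hat g$ is the convolution of $g_0$ with the modular function $\mu$. Matúš [20] proved that convolution with a modular polymatroid preserves the almost entropic cone. So if $d(v)\in\mathcal D$, then Proposition 3 and Lemma 4 show that $v$ is almost entropic. Lemma 3 is the converse.

**(a)** If $\mathcal D$ were a polytope for $N=4$, the equivalence would make the almost entropic cone on four variables polyhedral. Matúš [21] proved that it is not.

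**(b)** Rank functions of subspace arrangements satisfy Ingleton's inequality [22], which in information notation reads
$$
I(1;2)\le I(1;2\mid3)+I(1;2\mid4)+I(3;4).
$$
We use a standard violation. Let $\xi,\zeta$ be independent fair bits, and let $v$ be $1/8$ times the entropy function of $(\xi\wedge\zeta,\ \xi\vee\zeta,\ \xi,\ \zeta)$. For this $v$ the left side is positive and the right side is zero. Since $v([4])=1/4$, we have $d(v)\in\mathcal D$.

*Rate splitting.* Suppose $d(v)\in\mathcal R_{\rm split}$. The construction in Proposition 3 then gives a $g_0$ that is a nonnegative combination of functions $\mathbf 1[S\cap Q\ne\emptyset]$. For rational weights and rational $\mu$, König's theorem identifies a multiple of $\hat g$ with the rank function of a transversal matroid on groups of elements. Transversal matroids are linear. By continuity, $\hat g$ satisfies Ingleton's inequality for all weights. This contradicts Lemma 4.

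*Linear schemes.* A linear scheme [13] uses precoders $B_i\in\mathbb R^{n\times n_i}$. It achieves $d_i=n_i/n$ if, almost surely, the desired signal at each receiver $k$ adds $n_k$ dimensions to the span of the interference.

Let $\mu$ be uniform on $[n]$, and let $g_i(S)$ be $1/n$ times the rank of the rows of $B_i$ indexed by $S$. By Laplace expansion and the matroid union theorem ([13], [19, Chapter 42]), the faded signals of a set $I$ of transmitters almost surely span a space of dimension
$$
n\min_{S\subseteq[n]}\Big\{\sum_{i\in I}g_i(S)+\mu(S^c)\Big\}.
$$
Let $\Omega_k$ attain the minimum for $I=\mathcal N(k)\setminus\{k\}$. Decodability gives, for every $S$,
$$
d_k+\sum_{i\in\mathcal N(k)\setminus\{k\}}g_i(\Omega_k)+\mu(\Omega_k^c)\le\sum_{i\in\mathcal N(k)}g_i(S)+\mu(S^c).
$$
Since $g_k\le d_k$, taking $S=\Omega_k$ gives $g_k(\Omega_k)=d_k$. Then (9) follows.

Merge the slots that belong to the same sets $\Omega_k$. This gives a system on the fixed set $\{0,1\}^K$ in which every $g_i$ satisfies $g_i\le\mu$ and Ingleton's inequality. These conditions pass to limits, and atoms of mass zero can be deleted.

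So if $d(v)$ were a limit of linearly achievable points, it would have a slot system of this kind. There $g_0\le\mu$ implies $\hat g=g_0$. This again contradicts Lemma 4.

**(c)** Yashfe [23, Theorem 1] proved that no algorithm decides, given $N$ and an integer-valued set function on $[N]$, whether that function is almost entropic. Given such a function, reject it unless it is a polymatroid. Otherwise scale it by a positive rational so that $v([N])\le1/N$, and construct the channel and the vector $d(v)$. An algorithm for membership in $\mathcal D$ would then decide Yashfe's problem. ∎

## 7. Remaining questions

The least number of users for which $\mathcal D\ne\mathcal R_{\rm split}$ on some interference channel lies between 5 and 52, and we have not determined it. We also do not know whether the $O(\log\log P)$ gap in Theorem 1 can be replaced by a constant.
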